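# Universality of the tridiagonal form of Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the tridiagonal matrix that the Householder or Lanczos algorithm produces from an $N\times N$ real Wigner matrix. For Gaussian entries this is the Trotter–Dumitriu–Edelman model. For entries with a smooth density or a Gaussian component, we show that the whole tridiagonal matrix can be coupled with that model within Frobenius distance $N^{-1/2+\varepsilon}$. The exponent $1/2$ is optimal. We also show that, at every depth between $N^\varepsilon$ and $N-N^{\varepsilon}$, the entries fluctuate as independent Gaussian variables. Previous results of this kind were limited to a number of steps bounded by a small power of $N$.

## 1. Introduction and main results

We first describe the model and what is known about it. The results are stated in Section 1.5.

### 1.1. Tridiagonal form

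Let $H$ be a real symmetric $N\times N$ matrix and $v$ a cyclic unit vector. Orthonormalizing $v,Hv,H^2v,\dots$ gives a basis $q_1=v,q_2,\dots,q_N$ with

$$Hq_k=a_{k-1}q_{k-1}+b_kq_k+a_kq_{k+1},\qquad a_1,\dots,a_{N-1}>0,\quad a_0=a_N=0 .$$

Let $J(H,v)$ be the tridiagonal matrix of $H$ in this basis. It is the output of the Lanczos algorithm in exact arithmetic. For $v=e_1$ it is also the output of the Householder reduction. Note that

$$J(OHO^{T},v)=J(H,v)\qquad\text{for orthogonal }O\text{ with }Ov=v. \tag{1.1}$$

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

### 1.2. The class of matrices

A *Wigner matrix* is a real symmetric matrix $W$ whose entries on and above the diagonal are independent and centered, and satisfy the following conditions:

- The variables $\sqrt N\,W_{ij}$, $i<j$, have variance $1$.
- The variables $\sqrt N\,W_{ii}$ have a common variance, bounded away from $0$.
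- Each moment of these variables is bounded uniformly in $N,i,j$.

We call a Wigner matrix $H$ *regular* if the $\sqrt N H_{ij}$, $i<j$, have one fixed law, the $\sqrt N H_{ii}$ have another, and each of the two laws is of one of the following types.

- **(S)** It has a density $e^{-U}$, where $U\in C^\infty(\mathbb R)$ and every derivative of $U$ grows at most polynomially.
- **(G)** It is the convolution of some law with a nondegenerate Gaussian.

No moment beyond the second is prescribed. For a regular $H$, any fixed $v$ is almost surely cyclic.

### 1.3. The Gaussian case

The GOE is the Gaussian Wigner matrix $G$ with $\mathbb E G_{ij}^2=(1+\delta_{ij})/N$. By Trotter (1984) and Dumitriu and Edelman (2002), the coefficients of $J(G,v)$ are independent, and

$$b_k\sim \mathcal N(0,2/N),\qquad \sqrt N\,a_k\sim\chi_{N-k}. \tag{1.2}$$

We therefore measure the fluctuations of any $J(H,v)$ by the vector $\xi\in\mathbb R^{2N-1}$ with

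$$\xi_{2k-1}=\sqrt{N/2}\;b_k,\qquad \xi_{2k}=\sqrt2\,\bigl(\sqrt N\,a_k-\sqrt{N-k}\bigr). \tag{1.3}$$

### 1.4. Earlier work

The model (1.2) underlies the operator limits of Edelman and Sutton (2007) and Ramírez, Rider and Virág (2011). Its derivation uses rotational invariance at every step. For invariant ensembles with other potentials the tridiagonal form still has an explicit density; see Krishnapur, Rider and Virág (2016) and Balasubramanian, Magan and Wu (2023). For a non-Gaussian Wigner matrix no such formula is available, and independence is lost after the first step.

Universal behavior of matrix algorithms was observed numerically by Deift, Menon, Olver and Trogdon (2014). For the Lanczos algorithm, Garza-Vargas and Kulkarni (2020) obtained concentration over $O(\log N)$ steps from a random starting vector. Paquette and Trogdon (2023) proved universality of fluctuations for a fixed number of Krylov steps on sample covariance matrices. Ding and Trogdon (2024) and Chen and Trogdon (2024) allowed the number of steps to grow like a small power of $N$.

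The last two works treat the spectral measure of $(H,v)$ as a perturbation of its limit. That approach cannot reach a depth proportional to $N$. Indeed, the recurrence coefficients of the semicircle law equal $1$, while $a_k\approx\sqrt{1-k/N}$. We know of no earlier fluctuation result for non-Gaussian Wigner matrices at such depths.

### 1.5. Results

In the statements below, $H$ is a regular Wigner matrix, $v=v_N$ is any deterministic unit vector, and $\xi$ is defined by (1.3) from $J(H,v)$.

**Theorem 1.1 (Coupling of the whole matrix).** *For every $\varepsilon>0$ one can couple $J(H,v)$ with a matrix $J'$ distributed as in (1.2) so that*

$$\mathbb P\bigl(\|J(H,v)-J'\|_F\le N^{-1/2+\varepsilon}\bigr)\to1 .$$

Thus, up to a factor $N^\varepsilon$, the discrepancy accumulated over all entries is no larger than the fluctuation of a single entry. The bound cannot be replaced by $o(N^{-1/2})$, since $b_1=H_{11}$ when $v=e_1$.

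Theorem 1.1 leaves room for a few exceptional entries. The next result shows that these can occur only near the two ends of the matrix.

**Theorem 1.2 (Central limit theorem at every depth).** *Fix $\varepsilon\in(0,1)$. Let $c=c^{(N)}\in\mathbb R^{2N-1}$ be deterministic unit vectors, supported on $[N^\varepsilon,\,2N-N^\varepsilon]$, such that*

$$\sum_m\frac{|c_m|}{\sqrt{2N-m}}\le N^{-\varepsilon}. \tag{1.4}$$

*Then $\sum_m c_m\xi_m$ converges in law to $\mathcal N(0,1)$. In particular, for fixed $r$ and any distinct indices $m_1(N),\dots,m_r(N)\in[N^\varepsilon,2N-N^\varepsilon]$, the vector $(\xi_{m_1},\dots,\xi_{m_r})$ converges in law to a standard Gaussian vector.*

The right side of (1.4) cannot be replaced by a constant; see Remark 5.2.

**Corollary 1.3 (Stochastic Airy potential).** *Let $B$ be a standard Brownian motion. In law, uniformly for $x$ in compact subsets of $[0,\infty)$,*

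$$N^{1/3}\sum_{k\le xN^{1/3}}(2-2a_k-b_k)\ \longrightarrow\ \frac{x^2}{2}+2B(x).$$

The limit is the integrated potential of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+2B'(x)$. Thus this potential is present in the tridiagonal form of $H$ itself.

Regularity of $H$ is used only to extract a small Gaussian component (Lemma 2.3). Discrete entries, such as random signs, are not covered.

### 1.6. Strategy of the proof and organization of the paper

The relative entropy of a non-Gaussian Wigner matrix with respect to the GOE is typically of order $N^2$. We show that after taking the quotient by the rotations in (1.1), only a small power of $N$ remains.

Section 2 collects the facts we need about Wigner matrices and entropy. In Section 3 we rotate a Wigner matrix, keeping $v$ fixed, until it lies within Frobenius distance $N^{-1/2+\varepsilon}$ of a GOE matrix. A small Gaussian component turns this into an entropy bound, which yields Theorem 1.1.

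In Section 4 we show that a Gaussian component of variance $t$ erases the memory of the Lanczos recursion in $t^{-1}\log N$ steps. This is proved for the GOE, with a failure probability small enough to survive the change of measure. In Section 5 we restart the recursion periodically and complete the proofs.

Several ingredients are borrowed.

- Gaussian components were introduced into universality problems by Johansson (2001). The reverse heat flow is due to Erdős, Péché, Ramírez, Schlein and Yau (2010).
- Erdős, Schlein and Yau (2011) used control of eigenvalue locations to bound the entropy of the eigenvalues. Here the spectral weights of $v$ must be controlled as well. We do this by a dyadic transport in the spirit of Ajtai, Komlós and Tusnády (1984).
- The role of Chebyshev polynomials for matrix diffusions goes back at least to Cabanal-Duvillard (2001). See Edelman, Jeong and Nissim (2024) for the resulting dynamics of a fixed number of tridiagonal entries.
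- Modified Chebyshev moments are used to analyze the Lanczos algorithm in Chen and Trogdon (2024).

## 2. Wigner matrices and entropy

This section contains known results and two routine consequences of them.

### 2.1. Rigidity and spectral measures

Let $\sigma$ be the semicircle law on $[-2,2]$, let $m_\sigma(z)=\int(x-z)^{-1}\sigma(dx)$, and define $\gamma_i$ by $\sigma([-2,\gamma_i])=i/N$. For a symmetric matrix $W$ and a unit vector $x$, put $\mu_x(I)=|P_Ix|^2$, where $P_I$ is the spectral projection of $W$ onto $I$. An event holds *with overwhelming probability* if its complement has probability $O(N^{-D})$ for every $D$.

**Theorem 2.1.** *Let $W$ be a Wigner matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$, let $x$ be a deterministic unit vector, and let $\varepsilon>0$. With overwhelming probability, uniformly in $x$:*

1. *$|\lambda_i-\gamma_i|\le N^{-2/3+\varepsilon}\min(i,N+1-i)^{-1/3}$ for all $i$;*
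2. *$|\langle x,(W-z)^{-1}x\rangle-m_\sigma(z)|\le N^\varepsilon(N\eta)^{-1/2}$ for all $z=E+i\eta$ with $|E|\le10$ and $N^{-1+\varepsilon}\le\eta\le10$.*

Part 1 is from Erdős, Yau and Yin (2012); for our moment assumption see Erdős, Knowles, Yau and Yin (2013). Part 2 is the isotropic law of Bloemendal, Erdős, Knowles, Yau and Yin (2014). The normalization in those papers differs from ours by a scalar factor $1+O(1/N)$, which does not affect the bounds.

Part 1 gives $\|W\|\le2+N^{-1/2}$ with overwhelming probability. It also gives, for every $\varepsilon>0$ and large $N$,

$$\mathbb E\sum_i(\lambda_i-\gamma_i)^2\le N^{-1+\varepsilon}. \tag{2.1}$$

**Lemma 2.2.** *For every $\varepsilon>0$, the following holds with overwhelming probability, uniformly in $x$, with $K=N^\varepsilon$:*

$$|\mu_x(I)-\sigma(I)|\le K\sqrt{|I|/N}\quad\text{for all intervals }I\subset[-3,3]\text{ with }|I|\ge1/N. \tag{2.2}$$

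*Proof.* Work on the event of Theorem 2.1 and put $\eta_0=N^{-1+\varepsilon}$. Taking imaginary parts in part 2 shows that every interval of length $\eta_0$ has $\mu_x$-mass $O(N^{\varepsilon}\eta_0)$. This handles $|I|\le\eta_0$.

Let $I$ have endpoints $a<b$ and length $\ell>\eta_0$. Let $s(z)$ be the Stieltjes transform of $\mu_x-\sigma$, and let $h$ be the Poisson integral of $1_I$ at height $\eta_0$. Then

$$\int h\,d(\mu_x-\sigma)=\frac1\pi\,\mathrm{Im}\int_a^b s(E+i\eta_0)\,dE .$$

Move the contour up to height $\ell$. By part 2, the three sides of the resulting rectangle contribute $O(N^\varepsilon\sqrt{\ell/N})$.

Also $|1_I-h|(y)\le\sum_{e\in\{a,b\}}\min(1,\eta_0/|y-e|)$. Therefore $\int|1_I-h|\,d(\mu_x+\sigma)=O(N^\varepsilon\eta_0\log N)$. This proves (2.2) with $K=N^{3\varepsilon}$, and $\varepsilon$ is arbitrary. ∎

### 2.2. Extracting a Gaussian component

**Lemma 2.3.** *Let $H$ be regular, $\delta>0$ and $0<t'\le2N^{-\delta}$. There is a Wigner matrix $W$ such that the total variation distance between $H$ and $\sqrt{1-t'}\,W+\sqrt{t'}\,G$ tends to $0$. Here $G$ is a GOE matrix independent of $W$.*

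*Proof.* Let $X$ have one of the two entry laws and let $Z$ be an independent standard Gaussian. Fix a large integer $M$. For small $s$ we find a centered $\tilde X$ with variance $\operatorname{Var}X-s$ and moments bounded uniformly in $s$, such that

$$d_{TV}(X,\tilde X+\sqrt sZ)=O(s^{M-1/2}).$$

The lemma follows by taking $s=t'$ or $s=2t'$ and summing over the entries.

For type (G) the error can be made zero. For type (S), let $g$ be the density of $X$ and set

$$g_s=\sum_{j<M}\frac{(-s/2)^j}{j!}\,g^{(2j)} .$$

The derivative in $s$ of $e^{s\Delta/2}g_s$ telescopes to one term. This gives $\|e^{s\Delta/2}g_s-g\|_{L^1}\le s^M\|g^{(2M)}\|_{L^1}$.

The function $g_s$ has integral $1$, first moment $0$ and second moment $\operatorname{Var}X-s$. Moreover $|g_s-g|\le Cs(1+|x|)^Cg$, so $g_s$ can be negative only for $|x|\ge cs^{-1/C}$. Since $g$ has all moments, the negative part of $g_s$ has moments of orders $0,1,2$ of size $O(s^M)$.

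Normalize the positive part to a probability density. Then correct its mean and variance by an affine map. This moves the variable by $O(s^M)$ in $L^1$, which costs $O(s^{M-1/2})$ in total variation after $\sqrt sZ$ is added. ∎

### 2.3. Relative entropy

Write $D(X\,\|\,Y)$ for the relative entropy of the law of $X$ with respect to that of $Y$. It is jointly convex and does not increase under measurable maps. For any event $\mathcal B$,

$$\mathbb Q(\mathcal B)\le\frac{D(\mathbb Q\,\|\,\mathbb P)+\log2}{\log(1/\mathbb P(\mathcal B))}. \tag{2.3}$$

We also use the transport inequality of Talagrand (1996), in the form given by Otto and Villani (2000) and Cordero-Erausquin (2002). Suppose that $Y$ has density $e^{-V}$ on a convex subset of $\mathbb R^d$, with $\operatorname{Hess}V\ge\mathrm{Id}$. Then any $X$ can be coupled with $Y$ so that

$$\mathbb E|X-Y|^2\le2D(X\,\|\,Y). \tag{2.4}$$

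## 3. The entropy bound

In this section we compare $H$ with the GOE modulo the rotations that fix $v$.

### 3.1. Rotating one starting vector into another

The following deterministic lemma constructs a rotation that almost commutes with $W$.

**Lemma 3.1.** *Let $W$ be symmetric with $\|W\|\le2+N^{-1/2}$. Let $x,y$ be unit vectors that both satisfy (2.2) with some $K\ge1$. Then there is an orthogonal $R$ with $Rx=y$ and*

$$\|RW-WR\|_F\le CK(\log N)^{3/2}N^{-1/2}.$$

*Proof.* We may assume that $x$ and $y$ have nonzero projections on every eigenspace. Otherwise perturb them, double $K$, and use compactness of the orthogonal group.

At level $j$, partition $[-2,2]$ into intervals of length $\eta=4\cdot2^{-j}$. Extend the two extreme intervals outward by $N^{-1/2}$, so that the spectrum is covered. Stop at the level $j_*$ where $1/N\le\eta<2/N$. Put $\hat x_I=P_Ix/|P_Ix|$ and

$$x^{(j)}=\sum_{I\text{ of level }j}\sqrt{\mu_y(I)}\;\hat x_I ,$$

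omitting intervals that contain no eigenvalue. Then $x^{(0)}=x$.

*Passing from level $j$ to level $j+1$.* Let $I$ have children $I',I''$. If one of them contains no eigenvalue, then $P_Ix^{(j)}=P_Ix^{(j+1)}$ and we set $R_I=\mathrm{Id}$. Otherwise these two vectors have equal length and lie in the plane spanned by $\hat x_{I'}$ and $\hat x_{I''}$. Their angles with $\hat x_{I'}$ are

$$\alpha_x=\arctan\sqrt{\mu_x(I'')/\mu_x(I')},\qquad\alpha_y=\arctan\sqrt{\mu_y(I'')/\mu_y(I')}.$$

Let $R_I$ rotate this plane by $\alpha_y-\alpha_x$ and fix its orthogonal complement. The matrix $R_I-\mathrm{Id}$ has rank at most $2$ and is supported on the range of $P_I$. On that range, $W$ differs from a scalar by at most $|I|/2$. Hence

$$\|[R_I,W]\|_F\le C\,|I|\,|\alpha_x-\alpha_y|. \tag{3.1}$$

Suppose that $I$ is the $i$th interval from the nearest end. We claim that

$$\|[R_I,W]\|_F^2\le\frac{CK^2}{Ni}. \tag{3.2}$$

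If $i=1$ and $\eta\le N^{-1/2}$, this follows at once from (3.1).

In all other cases $|I|\le2\eta$. Each child has $\sigma$-mass at least $s=c\,\eta^{3/2}i^{1/2}$. Its $\mu_x$- and $\mu_y$-masses differ from its $\sigma$-mass by at most $d=K\sqrt{2\eta/N}$. If $d\le s/2$, the logarithms of the two mass ratios differ by at most $8d/s$, so $|\alpha_x-\alpha_y|\le2d/s$. If $d>s/2$, then $|\alpha_x-\alpha_y|\le\pi/2\le\pi d/s$. Now (3.1) gives (3.2).

The $R_I$ of a given level act on mutually orthogonal invariant subspaces of $W$. Their product $R_j$ maps $x^{(j)}$ to $x^{(j+1)}$, and by (3.2)

$$\|[R_j,W]\|_F^2\le CK^2N^{-1}\log N .$$

*The last level.* For $I$ of level $j_*$, the vectors $P_Ix^{(j_*)}$ and $P_Iy$ have equal length. If they differ, a reflection inside the range of $P_I$ maps one to the other. Its commutator with $W$ has Frobenius norm at most $C|I|$. The product $R_{j_*}$ of these reflections maps $x^{(j_*)}$ to $y$, and

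$$\|[R_{j_*},W]\|_F^2\le C\sum_I|I|^2\le C/N.$$

Take $R=R_{j_*}\cdots R_0$. Then $\|[R,W]\|_F\le\sum_j\|[R_j,W]\|_F$, and the sum has $O(\log N)$ terms. ∎

### 3.2. Comparison with the GOE

**Lemma 3.2.** *Let $W$ be a Wigner matrix and $\varepsilon>0$. For large $N$ one can define, jointly with $W$, a GOE matrix $G_0$ and a random orthogonal $O$ with $Ov=v$, such that*

$$\mathbb E\|OWO^T-G_0\|_F^2\le N^{-1+\varepsilon}.$$

*Proof.* Let $V$ be a Haar orthogonal matrix and $\lambda'$ the ordered spectrum of a GOE matrix, with $W,V,\lambda'$ independent. Write $W=Q\operatorname{diag}(\lambda)Q^T$. The matrix $VQ$ is Haar and independent of $\lambda'$. Hence

$$G_0=VQ\operatorname{diag}(\lambda')\,Q^TV^T$$

is a GOE matrix, and $\|VWV^T-G_0\|_F=|\lambda-\lambda'|$.

The vector $u=V^Tv$ is independent of $W$, so Lemma 2.2 applies to both $v$ and $u$. Choose measurably an orthogonal $R$ with $Rv=u$ that minimizes $\|[R,W]\|_F$. Lemma 3.1 bounds this minimum with overwhelming probability, and it never exceeds $2\|W\|_F$. Thus $\mathbb E\|[R,W]\|_F^2\le N^{-1+\varepsilon/2}$.

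The matrix $O=VR$ fixes $v$, and

$$\|OWO^T-G_0\|_F\le\|[R,W]\|_F+|\lambda-\lambda'|.$$

Apply (2.1) to $\lambda$ and to $\lambda'$. ∎

**Proposition 3.3.** *Let $H$ be regular, $\delta>0$ and $t=N^{-\delta}$. For large $N$ there are a random symmetric matrix $A$ and an independent GOE matrix $G$ such that*

$$D(A\,\|\,\mathrm{GOE})\le N^{2\delta}$$

*and the total variation distance between $J(H,v)$ and $J(\sqrt{1-t}\,A+\sqrt t\,G,\,v)$ tends to $0$.*

*Proof.* Take $W$ from Lemma 2.3 with $t'=1-(1-t)^2$. Take $O$ and $G_0$ from Lemma 3.2 with $\varepsilon=\delta$. Let $G_1,G$ be GOE matrices, independent of each other and of everything else, and put

$$A=\sqrt{1-t}\;OWO^T+\sqrt t\,G_1 .$$

The assertion about total variation follows from (1.1) and the invariance of the GOE under conjugation.

The matrix $\sqrt{1-t}\,G_0+\sqrt t\,G_1$ is GOE. Conditionally on $(W,O,G_0)$, it and $A$ are translates of the Gaussian law with density proportional to $\exp(-N\|X\|_F^2/4t)$. By joint convexity,

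$$D(A\,\|\,\mathrm{GOE})\le\frac{N}{4t}\,\mathbb E\|OWO^T-G_0\|_F^2\le N^{2\delta}.\qquad∎$$

## 4. Loss of memory in the Lanczos recursion

All matrices in this section are Gaussian and have size $n$. The vector $\xi$ is defined by (1.3) with $n$ in place of $N$. Our goal is the following estimate.

**Proposition 4.1.** *There is an absolute constant $C_0\ge7$ with the following property. Fix $\delta>0$ and let $n$ be large. Let $L$ be an integer with $n^\delta\le L\le n^{1/C_0}$, and let $0<t\le1/2$. Let $A,G$ be independent $n\times n$ GOE matrices, and let $\xi$ correspond to $J(\sqrt{1-t}\,A+\sqrt t\,G,\,e_1)$.*

*Then, on an extended probability space, there is a standard Gaussian vector $Z\in\mathbb R^{2L}$, independent of $A$, such that with probability at least $1-2e^{-L}$,*

$$|\xi_m-Z_m|\le L^{C_0}n^{-1/2}\qquad\text{for all }\ t^{-1}\log n\le m\le2L .$$

Throughout the proof, $n^\delta\le L\le n^{1/7}$. We write $X=O_*(\theta)$ if there is an absolute $C$ such that, for every fixed $r\ge1$ and all large $n$,

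$$(\mathbb E|X|^{rL})^{1/rL}\le L^C\theta .$$

These bounds multiply, by Hölder's inequality. They are preserved under sums of $L^{O(1)}$ uniformly bounded terms.

### 4.1. Moment bounds

Let $H$ now be a GOE matrix, $\nu$ its empirical eigenvalue distribution, and $\mu=\mu_{e_1}$.

**Lemma 4.2.** *Uniformly over polynomials $f$ of degree at most $4L$ with $|f|\le1$ on $[-2,2]$,*

$$\int f\,d(\nu-\sigma)=O_*(n^{-1}),\qquad\int f\,d(\mu-\sigma)=O_*(n^{-1/2}).$$

*Proof.* By the Chebyshev and Markov inequalities for polynomials, $|f|\le C$ and $|f'|\le CL^2$ on $[-2-L^{-2},2+L^{-2}]$. Also $|f(x)|\le(1+|x|)^{4L}$ everywhere. Let $\bar f$ agree with $f$ on that interval, and extend it continuously by constants.

We have $\mathbb P(\|H\|>2+u)\le2e^{-nu^2/4}$ (Davidson and Szarek, 2001). By Cauchy–Schwarz, replacing $f$ by $\bar f$ changes either integral by a variable whose $rL$-th moment norm is at most $C^Le^{-n/(8rL^5)}\le1/n$.

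As functions of $H$ in the Frobenius norm, $\int\bar f\,d\mu$ and $\int\bar f\,d\nu$ are Lipschitz with constants $CL^2$ and $CL^2n^{-1/2}$. By Gaussian concentration they differ from their means by $O_*(n^{-1/2})$ and $O_*(n^{-1})$, respectively. The two means coincide by rotational invariance. By (2.1) with $\varepsilon=\delta$, this common mean is within $CL^3/n$ of $\int f\,d\sigma$. ∎

### 4.2. Evolution of the Chebyshev moments

Define the polynomials $U_m$ by $\sum_mU_m(x)\zeta^m=(1-x\zeta+\zeta^2)^{-1}$. They are monic and orthonormal for $\sigma$, and $|U_m|\le m+1$ on $[-2,2]$. With square brackets denoting divided differences, the generating function gives

$$U_m[x,y]=\sum_{i+j=m-1}U_i(x)U_j(y),\qquad xU_m'-2U_{m-1}'=mU_m. \tag{4.1}$$

Integrating the first identity in $y$ and differentiating in $x$ gives $\int U_m[x,x,y]\,\sigma(dy)=U'_{m-1}(x)$. Consequently,

$$-\frac x2\,U_m'(x)+\int U_m[x,x,y]\,\sigma(dy)=-\frac m2\,U_m(x). \tag{4.2}$$

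Let $H(s)$ be the stationary solution of $dH=-\frac12H\,ds+d\mathsf B$, where $\mathsf B$ is the symmetric matrix Brownian motion with $\mathsf B(1)\sim\mathrm{GOE}$. Define $\tau\in[t,1]$ by $e^{-\tau}=1-t$. We may realize $A=H(0)$ and $\sqrt{1-t}\,A+\sqrt t\,G=H(\tau)$. Put

$$X_m(s)=\langle e_1,U_m(H(s))e_1\rangle,\qquad\hat X_m=\sqrt{n/2}\;X_m .$$

Then $X_0=1$. By Lemma 4.2, $\hat X_m=O_*(1)$ for $1\le m\le2L$.

**Lemma 4.3.** *There is a standard Gaussian vector $Z\in\mathbb R^{2L}$, independent of $H(0)$, such that $\hat X_m(\tau)=Z_m+O_*(n^{-1/2})$ for $t^{-1}\log n\le m\le2L$.*

*Proof.* For a symmetric matrix $M$ we have $d\mathsf B\,M\,d\mathsf B=n^{-1}\bigl((\operatorname{tr}M)\,\mathrm{Id}+M\bigr)ds$. Apply Itô's formula to $(z-H)^{-1}$ and expand in $1/z$. For a polynomial $f$, the process $\int f\,d\mu$ then has drift

$$\int\Bigl(-\frac x2f'(x)+\int f[x,x,y]\,\nu(dy)+\frac{f''(x)}{2n}\Bigr)\mu(dx).$$

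Its covariation with $\int g\,d\mu$ has rate $\frac2n\iint f[x,y]\,g[x,y]\,\mu(dx)\mu(dy)$.

By (4.2), for $1\le m,m'\le2L$,

$$d\hat X_m=\Bigl(-\frac m2\hat X_m+\rho_m\Bigr)ds+dM_m,\qquad d\langle M_m,M_{m'}\rangle=\Gamma_{mm'}\,ds,$$

where

$$\rho_m=\sqrt{\frac n2}\,\Bigl(\iint U_m[x,x,y]\,\mu(dx)(\nu-\sigma)(dy)+\frac1{2n}\int U_m''\,d\mu\Bigr),$$

$$\Gamma_{mm'}=\iint U_m[x,y]\,U_{m'}[x,y]\,\mu(dx)\mu(dy).$$

Use (4.1) and the identity $U_m[x,x,y]=\sum_{i+j+l=m-2}U_i(x)U_j(x)U_l(y)$. Both double integrals become sums of $L^{O(1)}$ products of single integrals. The integrands have degree at most $4L$ and are bounded by $L^{O(1)}$ on $[-2,2]$. Lemma 4.2 and orthonormality give, uniformly in $s$,

$$\rho_m=O_*(n^{-1/2}),\qquad\|\Gamma-\Lambda\|_F=O_*(n^{-1/2}),\qquad\Lambda=\operatorname{diag}(1,2,\dots,2L).$$

On an extension of the filtered space, write $dM=\Gamma^{1/2}d\beta$. Here $\beta$ is a standard Brownian motion in $\mathbb R^{2L}$ with respect to the filtration, so it is independent of $H(0)$.

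The matrix $\Delta=\Gamma^{1/2}-\Lambda^{1/2}$ satisfies $\Gamma^{1/2}\Delta+\Delta\Lambda^{1/2}=\Gamma-\Lambda$. Since $\Gamma\ge0$ and $\Lambda\ge\mathrm{Id}$, it follows that $\|\Delta\|_F\le\|\Gamma-\Lambda\|_F$. Duhamel's formula and the Burkholder–Davis–Gundy inequality, whose constant in $L^p$ is $O(\sqrt p)$, now give

$$\hat X_m(\tau)=e^{-m\tau/2}\hat X_m(0)+\sqrt m\int_0^\tau e^{-m(\tau-s)/2}\,d\beta_m(s)+O_*(n^{-1/2}).$$

Let $Z'$ be a standard Gaussian vector independent of everything else, and set

$$Z_m=e^{-m\tau/2}Z_m'+\sqrt m\int_0^\tau e^{-m(\tau-s)/2}\,d\beta_m(s).$$

The vector $Z$ is standard Gaussian and independent of $H(0)$. Finally, $e^{-m\tau/2}\le n^{-1/2}$ when $mt\ge\log n$. ∎

### 4.3. From moments to recurrence coefficients

*Proof of Proposition 4.1.* Work at time $\tau$. Write the Gram matrix of $U_0,\dots,U_L$ in $L^2(\mu)$ as $\mathrm{Id}+E$. The product formula for Chebyshev polynomials gives

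$$\delta_{ij}+E_{ij}=X_{|i-j|}+X_{|i-j|+2}+\dots+X_{i+j}. \tag{4.3}$$

Thus $\|E\|_F=O_*(n^{-1/2})$.

Suppose that $\|E\|_F\le1/8$. Let $\Phi$ take the lower triangular part of a matrix and halve its diagonal. The map $Y\mapsto\Phi(E-YY^T)$ is a contraction of the ball $\|Y\|_F\le2\|E\|_F$. Its fixed point gives the Cholesky factor $S=\mathrm{Id}+Y$ of $\mathrm{Id}+E$, and

$$S=\mathrm{Id}+\Phi(E)+O(\|E\|_F^2).$$

The orthonormal polynomials $p_j$ of $\mu$ satisfy $U_k=\sum_{j\le k}S_{kj}p_j$. The leading coefficient of $p_k$ is $(a_1\cdots a_k)^{-1}$, and the sum of its roots is $b_1+\dots+b_k$. The polynomial $U_k$ is monic and has no term of degree $k-1$. Therefore

$$a_k=\frac{S_{kk}}{S_{k-1,k-1}},\qquad b_1+\dots+b_k=\frac{S_{k,k-1}}{S_{k-1,k-1}} .$$

Using (4.3), we obtain for $1\le k\le L$

$$a_k=1+\tfrac12X_{2k}+O(\|E\|_F^2),\qquad b_k=X_{2k-1}+O(\|E\|_F^2).$$

Hence, for $m\le2L$,

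$$|\xi_m-\hat X_m(\tau)|\le C\sqrt n\,\|E\|_F^2+CLn^{-1/2}. \tag{4.4}$$

Apply Markov's inequality with the $L$th moment to $\|E\|_F$ and to the sum of the absolute errors in Lemma 4.3. With probability at least $1-2e^{-L}$, both are at most $L^Cn^{-1/2}$. If $C_0$ is large enough, this is less than $1/8$, and (4.4) gives the proposition. ∎

## 5. Completing the proofs

In each proof we choose a small $\delta>0$ and put $t=N^{-\delta}$. By Proposition 3.3, we may replace $H$ by

$$H=\sqrt{1-t}\,A+\sqrt t\,G,\qquad D(A\,\|\,\mathrm{GOE})\le N^{2\delta}. \tag{5.1}$$

Indeed, the two tridiagonal forms can be coupled so that they agree with probability $1-o(1)$.

### 5.1. Proof of Theorem 1.1

Consider the vector $Y=(\sqrt{N/2}\,b,\ \sqrt N\,a)$, and let $Y'$ be the same vector under the law (1.2). If $A$ in (5.1) were GOE, then $H$ would be GOE. So $D(Y\,\|\,Y')\le N^{2\delta}$.

The density of $Y'$ is proportional to a product of factors $e^{-y^2/2}$ and $y^{j}e^{-y^2/2}1_{y>0}$ with $j\ge0$. Thus (2.4) applies. It gives a coupling with

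$$\mathbb E\|J(H,v)-J'\|_F^2=\frac2N\,\mathbb E|Y-Y'|^2\le4N^{-1+2\delta}.$$

Take $\delta<\varepsilon$ and use Markov's inequality. ∎

### 5.2. Restarting the recursion

Fix $\varepsilon\in(0,1)$, and put $\delta=\varepsilon/(10C_0)$ and $L=2\lceil N^{4\delta}\rceil$. For a residue $h$ modulo $L$, define

$$\mathcal K_h=\{k\ge0:\ k\equiv h \pmod L,\ N-k\ge N^\varepsilon/2\},$$

$$\mathcal M_h=\bigcup_{k\in\mathcal K_h}\{m\in\mathbb Z:\ 2k+\sqrt L\le m\le2k+2L\}.$$

**Proposition 5.1.** *For any choice of $h=h(N)$, one can couple $\xi$ with independent standard Gaussians $(Z_m)_{m\in\mathcal M_h}$ so that, with probability tending to $1$,*

$$|\xi_m-Z_m|\le\frac{2L^{C_0}}{\sqrt{2N-m}}\qquad\text{for all }m\in\mathcal M_h. \tag{5.2}$$

*Proof.* We first work under the measure $\mathbb P_0$ for which $A$ in (5.1) is GOE.

*Step 1: the state after $k$ steps.* Let $\mathcal F_k$ be generated by $A$ and $Gq_1,\dots,Gq_k$. It determines $q_1,\dots,q_{k+1}$ and $\xi_1,\dots,\xi_{2k}$. Put $n=N-k$. Let $O_k$ be an $N\times n$ matrix whose columns form an orthonormal basis of $\{q_1,\dots,q_k\}^\perp$, starting with $q_{k+1}$. Choose it as a measurable function of $q_1,\dots,q_{k+1}$. For a matrix $M$, write

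$$M_k=\sqrt{N/n}\;O_k^TMO_k .$$

The lower right $n\times n$ block of $J(H,v)$ is $\sqrt{n/N}\,J(H_k,e_1)$. By (1.3), $\xi_{2k+m}$ is exactly the $m$th fluctuation variable of $J(H_k,e_1)$.

For a fixed unit vector $q$, the compression of a GOE matrix $G$ to $q^\perp$ is a rescaled GOE matrix independent of $Gq$. By induction, $G_k$ is an $n\times n$ GOE matrix independent of $\mathcal F_k$.

We also need the law of $A_k$. The same induction, applied to $H$ alone, shows that $H_k$ is GOE. The matrix $H^\perp=\sqrt t\,A-\sqrt{1-t}\,G$ is GOE and independent of $H$, while $O_k$ is a function of $H$. So $H_k^\perp$ is GOE and independent of $H_k$. Hence $A_k=\sqrt{1-t}\,H_k+\sqrt t\,H_k^\perp$ is GOE.

Since $A_k$ is $\mathcal F_k$-measurable, $A_k$ and $G_k$ are independent GOE matrices.

*Step 2: construction of the Gaussians.* For $k\in\mathcal K_h$ and large $N$ we have $n^\delta\le L\le n^{1/C_0}$ and $t^{-1}\log n\le\sqrt L$. Thus Proposition 4.1 applies to $(A_k,G_k)$.

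Take from that proposition the conditional law of $Z$ given the initial matrix and the first $2L$ fluctuation variables. Using fresh randomness, sample $Z^{(k)}$ from this law at $(A_k,\xi_{2k+1},\dots,\xi_{2k+2L})$.

In Proposition 4.1, $Z$ is independent of the initial matrix. By Step 1, $Z^{(k)}$ is therefore standard Gaussian conditionally on $\mathcal F_k$ and all earlier auxiliary randomness. It is also measurable with respect to $\mathcal F_{k+L}$ and its own auxiliary randomness. It follows that the vectors $Z^{(k)}$, $k\in\mathcal K_h$, are independent, and that they are jointly independent of $A$.

Put $Z_{2k+m}=Z_m^{(k)}$. For $m\ge2k$ we have $N-k\ge(2N-m)/2$. Hence the event $\mathcal B$ that (5.2) fails satisfies $\mathbb P_0(\mathcal B)\le2Ne^{-L}$.

*Step 3: change of measure.* Give $A$ its actual law and keep the same construction. The new measure $\mathbb P$ has a density with respect to $\mathbb P_0$ that depends only on $A$. So the $Z_m$ are still independent standard Gaussians, and $D(\mathbb P\,\|\,\mathbb P_0)\le N^{2\delta}$. By (2.3),

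$$\mathbb P(\mathcal B)\le\frac{N^{2\delta}+\log2}{L-\log2N}\to0.\qquad∎$$

### 5.3. Proof of Theorem 1.2

Let $m\in[N^\varepsilon,2N-N^\varepsilon]$. Let $k$ be the largest integer with $k\equiv h\pmod L$ and $2k<m$. Then $k\in\mathcal K_h$, and $m\notin\mathcal M_h$ only if $m-2k<\sqrt L$. This has two consequences:

- The index $m$ is missed by $\mathcal M_h$ for at most $\sqrt L$ of the $L$ residues $h$.
- If $m\notin\mathcal M_h$, then $m\in\mathcal M_{h+L/2}$.

Write $c=c'+c''$, where $c'$ is the restriction of $c$ to $\mathcal M_h$. By averaging over $h$, we can choose $h$ so that $|c''|^2\le L^{-1/2}$.

By Proposition 5.1 and (1.4), with probability tending to $1$,

$$|\langle c',\xi\rangle-\langle c',Z\rangle|\le2L^{C_0}N^{-\varepsilon}=o(1).$$

Since $|c'|\to1$, the variable $\langle c',\xi\rangle$ converges in law to $\mathcal N(0,1)$. The same argument with $h+L/2$ shows that $\langle c'',\xi\rangle\to0$ in probability. This proves the first assertion.

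A unit vector supported on $r$ indices in $[N^\varepsilon,2N-N^\varepsilon]$ satisfies the hypotheses with $\varepsilon/3$ in place of $\varepsilon$, for large $N$. The second assertion follows by the Cramér–Wold device. ∎

### 5.4. Proof of Corollary 1.3

By (1.3), uniformly for bounded $x$,

$$N^{1/3}\sum_{k\le xN^{1/3}}(2-2a_k-b_k)=\frac{x^2}2-\sqrt2\,N^{-1/6}\sum_{m\le2\lfloor xN^{1/3}\rfloor}\xi_m+o(1).$$

Take $\varepsilon=1/10$ in Section 5.2 and split the last sum into three parts.

First consider $m\le N^\varepsilon$. Theorem 1.1 and (1.2) give $\sum_{m\le N^\varepsilon}\xi_m^2=O(N^\varepsilon)$ in probability. Hence $\sum_{m\le N^\varepsilon}|\xi_m|=o(N^{1/6})$ in probability.

The other indices lie either in $\mathcal M_0$ or in $\mathcal M_{L/2}\setminus\mathcal M_0$. In each of these two sets, Proposition 5.1 replaces the partial sums by Gaussian ones, with a uniform error $O(L^{C_0}N^{-1/6})=o(1)$. The second set has density $O(L^{-1/2})$, so its contribution vanishes by Doob's inequality. The first set has density $1-o(1)$, so its contribution converges to $2B(x)$. ∎

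**Remark 5.2.** Take $c_{2k}=\sqrt{2(N-k)/(N(N-1))}$ and $c_{2k-1}=0$. This is a unit vector, and the sum in (1.4) is at most $1$. The identity $\operatorname{tr}H^2=\operatorname{tr}J(H,v)^2$ reads

$$N\operatorname{tr}H^2=N(N-1)+2\sqrt{N(N-1)}\,\langle c,\xi\rangle+2\sum_k\xi_{2k-1}^2+\sum_k\xi_{2k}^2 .$$

By Theorem 1.1, the last two terms add up to $3N+o(N)$ in probability. Hence $\langle c,\xi\rangle=\frac12(\operatorname{tr}H^2-N-2)+o(1)$. This is asymptotically Gaussian with variance $(m_4-1)/2$, where $m_4=\mathbb E(\sqrt NH_{12})^4$.

For $\varepsilon<1/2$, Theorem 1.1 also shows that deleting the first and last $N^\varepsilon$ coordinates of $c$ changes $\langle c,\xi\rangle$ by $o(1)$. So universality fails when the right side of (1.4) is a constant.
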